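\documentclass[10pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[totalheight=22 true cm,totalwidth=14 true cm]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\LL{\mathbb L}
\def\cX{\mathcal X}\def\cS{\mathcal S}\def\cO{\mathcal O}\def\cL{\mathcal L}
\def\sH{\mathscr H}\def\kt{\widetilde k}\def\ve{\varepsilon}
\def\End{\mathrm{End}}\def\Hom{\mathrm{Hom}}\def\AS{\mathrm{AS}}\def\st{\mathrm{st}}
\def\la{\langle}\def\ra{\rangle}

\title{A Turrittin theorem for integrable connections\\ on $p$-adic analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
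\setcounter{section}{-1}

\section{Introduction}
\subsection{The local structure of $p$-adic differential equations}

An integrable connection on a complex manifold is locally trivial, so that a local problem arises only at its singularities. There the answer is Turrittin's theorem, extended to all dimensions by Mochizuki \cite{Mo} and Kedlaya \cite{KeGFS}: after a blow-up and a ramified covering, the connection is formally a direct sum of regular connections twisted by connections of rank one. Over a $p$-adic field the problem arises even in the absence of singularities, because solutions need not converge on the disks where the equation is defined.

Baldassarri \cite{Ba} measured this defect by a normalized radius of convergence and proved its continuity on curves. He also singled out, in any dimension, the connections for which there is no defect, and called them Robba connections. They are the $p$-adic counterpart of regular connections. How far is an arbitrary connection from being one of them? We show that the answer is the same as in Turrittin's theorem.

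Let $k$ be an algebraically closed complete extension of $\Q_p$, with residue field $\kt$. Smooth spaces are smooth in the sense of Berkovich \cite{Be}. This covers analytifications of smooth varieties, and overconvergent connections on affinoids. A \emph{connection} is a vector bundle with an integrable connection.

\begin{defn}\label{robba}
Let $M$ be a connection on $X$ and $U$ a subset of $X$. We say that $M$ is \emph{Robba on $U$} if $\gamma^*M$ is trivial for every morphism $\gamma:D\to X$ with image in $U$, where $D$ is an open disk over a complete extension of $k$. We say that $M$ is \emph{solvable at $x$} if it is Robba on $\{x\}$.
\end{defn}

A Robba connection in this sense is trivial on every open polydisk, as one sees by restriction to generic lines. So it is one in the sense of \cite{Ba}, and its normalized radius is identically $1$ for every choice of formal model.

\begin{exa}
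Let $\pi^{p-1}=-p$ and let $x$ be the point $t_{0,1}$ of the $T$-line. The equation of $\exp\pi T$ is solvable at $x$, but is Robba on no neighborhood of $x$. It becomes trivial near $x$ on the covering $Z^p-Z=T$. The equation of $T^\alpha$ behaves differently, because a covering multiplies its exponent along a suitable annulus by a non-zero integer. If $\alpha\in\Z_p\setminus\Q$, it is Robba but no \'etale neighborhood of $x$ trivializes it. If $\alpha\notin\Q_p$, no \'etale neighborhood of $x$ makes it Robba.
\end{exa}

So coverings, Robba factors and twists of rank one must all occur in a general structure theorem. Our main result is that nothing else does.

\begin{thm}\label{main}
Let $X$ be a smooth $k$-analytic space of any dimension and $E$ a connection on $X$. Every point of $X$ has an \'etale neighborhood $X'$ such that
$$E_{|X'}\;\cong\;\bigoplus_i L_i\otimes M_i\,,$$
where the $L_i$ are connections of rank one and the $M_i$ are Robba connections on $X'$.
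\end{thm}

There is no assumption of solvability, of Frobenius structure, or on the exponents. The core of the proof is a statement about \emph{Abhyankar points}, the points $x$ for which
$$d(x):=\mathrm{tr.deg}\,\big(\widetilde{\sH(x)}/\kt\big)+\dim_\Q\big(|\sH(x)^\times|/|k^\times|\big)\otimes\Q$$
equals $\dim X$.

\begin{thm}\label{solv}
A connection which is solvable at an Abhyankar point $x$ is Robba on some \'etale neighborhood of $x$.
\end{thm}

\begin{cor}\label{alter}
Let $E$ be a connection on a smooth proper $k$-variety $\cX$. There is an alteration $\mathcal Y\to\cX$, with $\mathcal Y$ smooth, such that the inverse image of $E$ has the form of theorem \ref{main} locally for the usual topology of $\mathcal Y^{\rm an}$.
\end{cor}

\begin{cor}\label{isoc}
Let $\mathcal E$ be an overconvergent isocrystal, with coefficients in $k$, on a smooth connected $\kt$-variety. There is a finite extension of the function field such that, at every divisorial valuation of that extension, the differential module attached to $\mathcal E$ satisfies the Robba condition.
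\end{cor}

Let us compare with earlier work. On curves, the continuity theorem of \cite{Ba} was extended to all radii by Pulita \cite{Pu}, Poineau and Pulita \cite{PP}, and Kedlaya \cite{Ke15}. For solvable modules on an annulus, the $p$-adic Turrittin theorem is the local monodromy theorem of Andr\'e, Kedlaya and Mebkhout \cite{An,Ke04,Me}. Kedlaya removed the Frobenius structure from it in \cite{Ke15}, and gave a version for families of annuli in \cite{Ke25}. Diao, Moon and Yao \cite{DMY} recently showed that a connection on a curve is potentially trivial near a point of type (4).

In higher dimension the closest result is Kedlaya's semistable reduction theorem for overconvergent $F$-isocrystals \cite{KeIV}, for which another approach is given in \cite{Ke25}. Du \cite{Du} has extended it to modules with Frobenius structure defined only near a divisor. Corollary \ref{isoc} is the elimination of wild ramification in that theorem, for arbitrary isocrystals. Theorem \ref{main} applies to all connections, and those coming from isocrystals are very special among them. We prove nothing about the exponents of the $M_i$, nor about boundary points of non-overconvergent connections.

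\subsection{Basic definitions and description of contents}

We fix $\pi$ with $\pi^{p-1}=-p$ and put $\omega=|\pi|$. For a connection $M$ on a connected space, $\la M\ra$ is the tannakian category it generates. Its group is the \emph{monodromy group} of $M$. Restriction and pull-back can only shrink this group. So in a filtered system of neighborhoods it is eventually constant, and we then call it \emph{stable}. A $\mu_p$-torsor is identified with a connection of rank one.

The germ of a smooth space at a point is the germ of a smooth affine variety $\cX$, by Krasner's lemma, and the same holds for \'etale neighborhoods. A \emph{semialgebraic} subset of $\cX$ is a finite boolean combination of conditions $|f|\le|g|$, with $f,g$ regular. These conditions also make sense for valuations of higher rank.

Section 1 collects what we need on disks and annuli. In section 2 we show that, on a curve, a connection which is Robba up to a central $\mu_p$ can be corrected by a $\mu_p$-torsor. Section 3 treats Abhyankar points and families of annuli. Section 4 is the main step. It proves a monodromy theorem on a curve over a field whose valuation has higher rank. The theorems are deduced in section 5.

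Several ideas are borrowed. The use of compactness and induction on the space of valuations comes from \cite{KeIV}, and the tannakian treatment of wild monodromy from \cite{An,Ke15}. Invariance under translations at a point of type (4) is used in \cite{Ke15}, and the approximate inverse of \S\ref{spread} goes back to Robba and Dwork \cite{DR}. In \cite{KeIV} the Frobenius structure forces the radii to vary linearly as one approaches the boundary. We have no such information. Instead we pass to an ultraproduct and work at a single infinitesimal scale. The radii at that scale are controlled by the algebraic coverings which the inductive hypothesis provides at nearby valuations.

\section{Differential systems on disks and annuli}

In this section and the next, $C$ is an algebraically closed complete extension of $k$.

\subsection{Review of classical results}\label{review}

Let $y$ be a point of type (2) or (3) of a smooth $C$-curve. Over a large complete field $\Omega$ there is a rational point $\xi$ above $y$. The maximal open disk around $\xi$ which lies above $y$ is the \emph{generic disk} $D_y$, and we give it radius $1$. Let $M$ have rank $\mu$. Its \emph{breaks} $b_1\ge\dots\ge b_\mu\ge0$ at $y$ are defined by the condition that $e^{-b_i}$ is the largest radius on which $M$ has $\mu-i+1$ independent solutions at $\xi$. We put $I=I(M)=b_1$. If a coordinate $t$ maps $D_y$ isomorphically onto a disk of radius $\rho$, we put $R_i=\rho e^{-b_i}$ and $R=R_1$. Along the skeleton of an annulus, these quantities are regarded as functions of $\log|t|$.

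\begin{enumerate}
\item[(a)] \cite[\S5]{Ba} If $G_n$ is the matrix of $\nabla(d/dt)^n/n!$, then
$$R=\min(\rho,\liminf|G_n(y)|^{-1/n}),\qquad |G_n(y)|\le c\,n^{\mu-1}R^{-n},$$
where $c$ is bounded in terms of $G_0,\dots,G_{\mu-1}$. It follows that $I$ is convex and continuous along the skeleton of an annulus, up to and including an end point near which $M$ is defined. Another consequence is the \emph{transfer theorem}: if $y$ is the boundary of a disk on which $M$ is defined, $M$ is trivial on all its open subdisks of radius $R$. In particular, along a segment in a disk, $I$ has slope $\ge1$ wherever it is positive.
\item[(b)] \cite[11.3.2]{Ke22}, \cite[\S4]{Ba} On an annulus, $b_1+\dots+b_i$ is convex and piecewise affine, with slopes in $\frac1{\mu!}\Z$. At a point of type (2), $I$ belongs to $\log|C^\times|$.
\item[(c)] \cite[12.4.1, 12.4.2]{Ke22} Suppose that on an open annulus $b_1+\dots+b_i$ is affine and $b_i>b_{i+1}$. Then $M$ has a direct sum decomposition separating the first $i$ breaks. The same holds on an open disk if, near its boundary, $R_1\cdots R_i$ is constant and $R_i<R_{i+1}$.
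\item[(d)] \cite[10.6.2, 10.6.7]{Ke22} Let $H$ be a finite unramified extension of the completion of a field $K(t)$ for a Gauss norm. A differential module over $H$ is a direct sum of modules having a single break. After a tame extension, a module of single break $b>0$ is a direct sum of modules $V$ with $I(\End\, V)<b$.
\item[(e)] \cite[3.3.9]{KX} Consider a connection on a polyannulus, whose base field may itself carry derivations with respect to residually separating coordinates. At the Gauss points, the maximum of $I$ over all coordinate directions is a convex, locally polyhedral function of the logarithms of the radii. Its slopes lie in $\frac1{\mu!}\Z$.
\end{enumerate}

By transfer, $M$ is Robba on $U$ as soon as it is solvable at every point of $U$, and it is Robba on an annulus as soon as $I=0$ on the skeleton. We use two deeper results on curves.

\begin{thm}\label{lmt} \emph{\cite[22.1.4]{Ke22}}
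Let $M$ be a connection on an annulus $1<|t|<\beta$ with $I\to0$ as $|t|\to1$. Then $M$ is Robba, near that end, on the covering defined by some finite separable extension of $\widetilde C((1/t))$.
\end{thm}

\begin{thm}\label{type4} \emph{\cite[4.5.15]{Ke15}}
The radii of convergence of the solutions of a connection on a disk are constant near every point of type (4).
\end{thm}

\subsection{Coverings}\label{covers}

Let $Y'\to Y$ be a finite \'etale Galois covering and $y'$ a point above $y$. The stabilizer $P$ of $D_{y'}$ is the wild inertia group. Let $z$ be a normalized coordinate on $D_{y'}$, centered at $\xi'$, and put $d(g)=|z(g\xi')|$. Then $\prod_{g\in P}g^*z$ is a coordinate on $D_y$, so that
\begin{equation}\label{herbrand}
\{|z|<\ve\}\ \text{ covers the disk of radius }\prod_{g\in P}\max(\ve,d(g)),\text{ with group }\{g: d(g)<\ve\}.
\end{equation}

\begin{lemma}\label{tame}
A connected finite \'etale Galois covering of an open annulus, which splits over all generic disks, is a Kummer covering of degree prime to $p$.
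\end{lemma}
\begin{proof}
At a point of type (2) of the skeleton, the reduction is a separable covering of the projective line. It is \'etale outside $0$ and $\infty$, by transfer. It is tame at $0$ and $\infty$, since otherwise $P\ne1$ at nearby points. So it is Kummer. The covering is also tame at points of type (3). Hence it is Kummer of degree prime to $p$ locally along the skeleton, and therefore globally.
\end{proof}

Let now $F$ be an algebraically closed valued field, of any rank, and $Y$ a curve over $F$. An \emph{$F$-vertex} is a valuation of $F(Y)$ whose residue field is transcendental over that of $F$. An \emph{$F$-disk} (resp. \emph{$F$-annulus}) is a set $\{|z_1|<1,\dots,|z_m|<1\}$ in an affine open subset of $Y$, together with an \'etale function $t$ which maps it bijectively onto an open disk (resp. annulus) with radii in $|F^\times|$. The semistable reduction theorem over valuation rings \cite{Te} has two consequences.

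\begin{enumerate}
\item[(f)] A valuation of $F(Y)$ which extends that of $F$ and is not a vertex lies in arbitrarily small $F$-disks or $F$-annuli.
\item[(g)] For a covering of bounded degree, the conditions ``unramified at a given vertex'' and ``split over a given disk'' are first order conditions on the coefficients.
\end{enumerate}
For (g), note that each condition, and also its negation, is certified by a semistable model. Such a model involves finitely many equations and inequalities, and one applies compactness. We also use that the theory of algebraically closed valued fields eliminates quantifiers. Thus an equivalence relation defined over $F$, with finitely many classes, has a point of $F$ in each class.

\subsection{Descent by Frobenius}\label{frob}

Let $q$ be a power of $p$. Suppose that $M$ is defined on a disk or annulus centered at $0$, and is trivial on every disk $|t-\xi|\le\omega^{p/q}|\xi|$. These disks contain the orbits of $\mu_q$, so the Taylor series defines an action of $\mu_q$ on $M$. Hence $M$ is the inverse image, under $T=t^q$, of a connection $M'$, its \emph{antecedent} \cite[\S10.4]{Ke22}. This construction respects tensor products. For $\lambda>\omega^{p/q}|\xi|$, $M$ is trivial on $D(\xi,\lambda^-)$ if and only if $M'$ is trivial on $D(\xi^q,(\lambda^q)^-)$.

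Let $\AS(f)$ be the $\mu_p$-torsor of $p$-th roots of $1+\pi^pf$. It is trivial if $|f|<1$ or if $f$ is constant. There is $\eta_0>0$ such that, as long as all the functions involved are bounded by $e^{\eta_0}$,
$$\AS(f+g)\cong\AS(f)\otimes\AS(g),\qquad \AS(f^p)\cong\AS(f),\qquad I(\AS(f))\le\log^+|f|.$$
The second rule follows by expanding $(1+\pi f)^p$. Moreover $\AS(ct)$ is trivial on $|t|<\lambda$ if and only if $|c|\lambda\le1$.

\begin{lemma}\label{normal}
Let $L$ be a $\mu_p$-torsor on a closed disk or annulus, with $I(L)\le\eta$ at the boundary, where $0<\eta<-\log\omega$. Then $L\cong\AS(f)$ with $|f|\le e^{p\eta}$.
\end{lemma}
\begin{proof}
Let $q=p^h$ be maximal with $\omega^{p/q}<e^{-\eta}$. The antecedent of $L$ is the torsor of $p$-th roots of some $T^m(1+w)$, with $|w|<1$. Substitute $T=T_1^p$, and let $w'$ be obtained from $w$ by taking $p$-th roots of the coefficients. Then $1+w(T_1^p)=(1+w'(T_1))^p(1+w_1)$ with $|w_1|\le|p||w|^{1/p}$. After $h$ such steps we have $|w_h|\le|p|^{1+\dots+p^{1-h}}=\omega^{p-p/q}$. So $|f|\le\omega^{-p/q}\le e^{p\eta}$.
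\end{proof}

\subsection{Monodromy groups}

\begin{lemma}\label{central}
Let $M$ have connected monodromy group $G$. Let $G_s$ be the group of semisimple elements of the center, and $V$ a faithful representation of $G/G_s$. Let $D$ be a generic disk as in (d). Suppose that, for every $\lambda<1$, the solutions of $\End\,V$ on $D$ of radius $>\lambda$ form the fiber of a subconnection. Then $V$ is trivial on $D$. Consequently the $G_s$-isotypic components $M_\chi$ of $M$ have $\End\,M_\chi$ trivial on $D$.
\end{lemma}
\begin{proof}
The group $G/G_s$ has no central semisimple element $\ne1$. Indeed a semisimple lift of such an element acts trivially on the Lie algebras of $G_s$ and $G/G_s$, hence on that of $G$.

Suppose that $V$ has first radius $\lambda<1$. Let $\Gamma\ne1$ be its monodromy group on a slightly larger disk. By (d), $\Gamma$ is diagonalizable. The algebra $(\End\,V)^\Gamma$ is stable under $G$ by hypothesis. As $G$ is connected, it fixes the central idempotents of this algebra, which are the projectors onto the eigenspaces of $\Gamma$. So $\Gamma$ is central in $G/G_s$, a contradiction.
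\end{proof}

\begin{lemma}\label{disks}
Let $B_1\supset B_2\supset\cdots$ be open disks on which $M$ has stable monodromy group $G$. Suppose that every object of $\la M\ra$ has the following property along the segment joining the boundaries of the $B_n$, for $n$ large: its breaks are affine, and either $I=0$ or $R$ is constant. If $G$ is connected, it is a torus. Otherwise it has a character of order $p$.
\end{lemma}
\begin{proof}
We apply (c) repeatedly, and then transfer. We find that every object is a direct sum of a trivial connection and of connections with a single positive break along the segment. If $G$ is connected, lemma \ref{central} applies and gives $G=G_s$. Otherwise, let $Y\to B_n$ be the connected covering with group $\pi_0(G)$. The trivial summand of the direct image of $\cO_Y$ has rank one. So $Y$ is connected above a generic disk, and $\pi_0(G)$ is a $p$-group.
\end{proof}

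\section{Twisting by a torsor}
\subsection{The case of an annulus}

In this section $W$ is a connection on a smooth $C$-curve, such that $\End\,W$ and $W^{\otimes p}$ are Robba.

\begin{lemma}\label{approx}
Let $Y$ be an affinoid in that curve and $t$ an invertible \'etale coordinate on $Y$. Suppose that the disks $|t-\xi|<\omega^{1/q}|\xi|$ lift to $Y$ through every point. Then there is a $\mu_p$-torsor $L_q$ on $Y$ with $I(W\otimes L_q)\le c_0/q$ everywhere, where $c_0$ depends only on $p$.
\end{lemma}
\begin{proof}
The group $\mu_q$ acts freely on $Y$, by moving points inside the lifted disks. The connections $\End\,W$ and $W^{\otimes p}$ descend to $Y'=Y/\mu_q$. The descended objects are trivial on the disks of relative radius $\omega$ for $T=t^q$.

The Brauer group of $Y'$ vanishes. Indeed those of its completed residue fields do, by Tsen's theorem, and the underlying space has dimension one. So the descended algebra is $\End\,W'$ for a vector bundle $W'$, and its connection lifts to $W'$. The group $\mathrm{Pic}(Y')$ is divisible, being a quotient of a jacobian. After a twist we may therefore assume that $W'^{\otimes p}$ is the descent of $W^{\otimes p}$.

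On each of the above disks, $W'$ is then a sum of copies of a $\mu_p$-torsor. So it is trivial on the disks of relative radius $\omega^{p+1}$. Its inverse image on $Y$ has $I\le c_0/q$, and is of the form $W\otimes L_q$ with $L_q^{\otimes p}$ trivial.
\end{proof}

\begin{prop}\label{twistann}
If $W$ is defined on an open annulus, there is a $\mu_p$-torsor $L$ on it such that $W\otimes L$ is Robba.
\end{prop}
\begin{proof}
On a closed subannulus, lemma \ref{approx} applies to all $q$. For $q'\ge q$ we have $I(L_q\otimes L_{q'}^{-1})\le c_0/q$. By lemma \ref{normal} this torsor is $\AS(f)$ with $|f|\le e^{pc_0/q}$. On any given smaller annulus the non-constant part of $f$ has absolute value $<1$, once $q$ is large. There $L_q\cong L_{q'}$ for all $q'\ge q$, so that $I(W\otimes L_q)=0$. The torsors so obtained are unique by lemma \ref{tame}, and they glue.
\end{proof}

\subsection{The case of a point of type (2)}

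\begin{prop}\label{twist2}
If $W$ is defined near a point $y$ of type (2), there is a $\mu_p$-torsor $L$ near $y$ such that $W\otimes L$ is Robba.
\end{prop}
\begin{proof}
Embed a neighborhood of $y$ in a proper curve $\overline Y$ with good reduction, whose generic point is $y$ \cite[3.6.1]{Be}. Choose finitely many residue classes, with coordinates $z_i$, and put $Y_\ve=\overline Y\setminus\bigcup\{|z_i|<e^{-\ve}\}$. We arrange that $W$ is defined near some $Y_{\ve_0}$, and that $Y_0$ has an invertible coordinate $t$ with \'etale reduction. Lemma \ref{approx} applies to $Y_\ve$, with $\ve=c/q$, for a small fixed $c>0$ and all large $q$. Let $L_i$ be given by proposition \ref{twistann} on $e^{-\ve_0}\le|z_i|<1$. The constants in $O(\ve)$ below do not depend on $q$.

By lemma \ref{normal}, $L_q\otimes L_i^{-1}\cong\AS(f_i)$ on $e^{-\ve}\le|z_i|\le e^{-\ve/4}$, with $\log|f_i|\le O(\ve)$. On the annulus $A_i:e^{-\ve/2}\le|z_i|\le e^{-\ve/4}$ we may truncate the polar part of $f_i$ to a degree independent of $q$. We claim that there is a function $g$ on $Y_\ve$, with $\log|g|\le O(\ve)$, such that $\AS(f_i-g)\cong\AS(h_i)$ on $A_i$, where $h_i$ is holomorphic on $|z_i|\le e^{-\ve/4}$ and $\log|h_i|\le O(\ve)$.

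The group $H^1(\cO)$ of the reduction is spanned by classes killed by a power of Frobenius and by classes fixed by Frobenius. So it suffices to treat a polar part $af$, where $\log|a|\le O(\ve)$ and $f$ belongs to a fixed finite set of polar parts of the following two kinds. In the first, $f^{p^m}$ reduces to the polar part of a function; we use $\AS(af)\cong\AS(a^{p^m}f^{p^m})$. In the second, $f^p-f$ does; we write $a=a'^p-a'$ and use $\AS(af)\cong\AS(-a'^p(f^p-f))$. We then lift these functions to $\overline Y$. The errors are bounded by a fixed constant $<1$ times $e^{O(\ve)}$, so they are negligible for large $q$. This proves the claim.

Now glue $L_q\otimes\AS(-g)$ to the $L_i\otimes\AS(h_i)$ along the $A_i$. We get a torsor $L$ on $Y_{\ve_0}$ with $I(W\otimes L)\le O(\ve)$ at $y$. It agrees with $L_i$ on $e^{-\ve_0}\le|z_i|\le e^{-\ve_0/2}$, because $\AS(h_i)$ is trivial there. Two torsors with this last property differ by a torsor on $\overline Y$, so there are finitely many of them. One of them thus has $I(W\otimes L)=0$ at $y$. By convexity and transfer, $W\otimes L$ is Robba.
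\end{proof}

\section{Connections at an Abhyankar point}
\subsection{Good coordinates}

Let $x$ be an Abhyankar point of $\cX$ and $n=\dim\cX$. Functions $t_1,\dots,t_n$ are \emph{good coordinates} at $x$ if $x$ induces a Gauss norm on $k(t_1,\dots,t_n)$ and $\sH(x)$ is unramified over the completion of that field. By the generalized stability theorem \cite{Ku}, we get good coordinates by lifting a basis of $|\sH(x)^\times|/|k^\times|$ and a separating transcendence basis of the residue field.

The polydisk $|t_j-\xi_j|<|\xi_j|$ then lifts through each point $\xi$ above $x$, and every disk lying above $x$ is contained in such a polydisk. Let $D_j$ be its $j$-th coordinate disk, and $I_j$ the first break of $M$ on $D_j$. Then $M$ is solvable at $x$ if and only if all $I_j$ vanish.

\begin{lemma}\label{patch}
If $M$ is solvable at $x$, it is Robba on a semialgebraic set containing $x$.
\end{lemma}
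\begin{proof}
Take good coordinates as above, the first $m$ of which lift the basis of values. An algebraic \'etale correspondence identifies the germ at $x$ with a germ of $\mathbb A^m\times\mathcal Z$. The point lies above a divisorial point $z$ of $\mathcal Z$, and has logarithmic radii $a_0\in\R^m$ which are linearly independent modulo $\log|k^\times|$.

By (e), $\max_jI_j$ is a polyhedral function of $a$ near $a_0$. By (b), the constant terms of its affine pieces lie in $\log|k^\times|$. So it is affine near $a_0$. It is non-negative and vanishes at $a_0$, hence vanishes near $a_0$.

Let $U$ be the product of a small closed polyannulus and of the tube of a small affine open subset of the reduction at $z$. Then $M$ is solvable at the Shilov points of $U$. By the maximum principle its Taylor series converges on all polydisks $|t_j-\xi_j|<|\xi_j|$ in $U$. Every open disk in $U$ maps into one of them.
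\end{proof}

\subsection{Families of annuli}

\begin{lemma}\label{slices}
Let $D$ be an open disk with coordinate $u$, and $A$ an open annulus with coordinate $t$. Let $M$ be a connection on $D\times A$ which is Robba on every fiber above $D$. Then the first break $J$ of $\partial/\partial u$ at the Gauss point $|u|=\lambda$, $|t|=e^a$ is independent of $a$. If $M$ is trivial along one section $D\to D\times A$, then $J=0$ for all $\lambda$, and $M$ is trivial along every section.
\end{lemma}
\begin{proof}
The break in the direction $t$ is zero, so (e) shows that $J$ has slopes in $\frac1{\mu!}\Z$ as a function of $a$. For every $q$, $M$ has an antecedent $M'$ in the variable $t$, which is again Robba on the fibers. We have $J(M,a)=J(M',qa)$. So the slopes lie in $\frac q{\mu!}\Z$ for all $q$, and they vanish.

On $D\times\{|t-t_0|<|t_0|\}$, the Taylor series in $t$ identifies $M$ with the inverse image of its restriction to $t=t_0$. Every section lies in such a set. If $M$ is trivial along one section, it is thus trivial on one such set. The bounds (a) then give $J=0$ at $a=\log|t_0|$, hence for all $a$. So the Taylor series in $u$ converges on $D\times A$. It follows that $M$ is trivial along constant sections, and therefore along all sections.
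\end{proof}

Let $\cX\to\cS$ be a fibration in curves and $F$ the algebraic closure of $k(\cS)$, with some valuation. An $F$-disk or $F$-annulus in the generic fiber is described by first order conditions. After a finite extension of $k(\cS)$, it thus extends to a \emph{family} $U\to U_{\cS}$ over a semialgebraic set $U_{\cS}$ containing the valuation. The inverse image of this family over an open disk $D\to U_{\cS}$ is a product $D\times A$, because the radii are absolute values of invertible functions.

\begin{cor}\label{glue}
Let $M$ be Robba on all fibers of a family $U\to U_{\cS}$ of disks or annuli. If $M$ is Robba along one section, it is Robba on $U$.
\end{cor}
\begin{proof}
For annuli, apply lemma \ref{slices} to the projection of a disk of $U$. For disks, $M$ is the inverse image of a connection on $D$.
\end{proof}

\begin{cor}\label{skeleton}
Let $x$ be Abhyankar, with image $s$ in $\cS$, and give $F$ a valuation extending $s$. Let $M$ be Robba on an $F$-annulus $A$, and suppose that $x$ lies in the closure of its skeleton. After a finite extension of $k(\cS)$, the following holds. If $M$ is solvable at $x$, or if its restriction to an $F$-section of $A$ is solvable at $s$, then $M$ is solvable at $x$ and at all points of the skeleton.
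\end{cor}
\begin{proof}
After a finite extension, good coordinates at $s$, together with $t$, are good at all the points considered. The break in the direction $t$ vanishes. Lemma \ref{slices}, applied to $D_j\times A$, shows that the other $I_j$ are constant along the skeleton, and zero under the second hypothesis. They are continuous at $x$ by the argument of (a).
\end{proof}

\subsection{Extension of the decomposition by radii}\label{spread}

\begin{lemma}\label{riccati}
Let $V$ be a connection near an Abhyankar point $x$, and let $\lambda<1$. The solutions of $V$ on $D_j$ of relative radius $>\lambda$ form the fiber of a subconnection defined near $x$.
\end{lemma}
\begin{proof}
Put $H=\sH(x)$, $\partial=\partial/\partial t_j$ and $\rho=|t_j(x)|$. By (d), $V\otimes H=V'\oplus V''$, where $V'$ collects the radii $>\lambda$. Neither $\Hom(V',V'')$ nor its dual has a non-zero solution on $D_j$.

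Give $H[\partial]$ the norm $\|\sum a_i\partial^i\|=\max|a_i||i!|\rho^{-i}$. If a matrix operator $\cL=\partial+N$ has no non-zero solution on $D_j$, then $H[\partial]^m\cL$ is dense in $H[\partial]^m$. Otherwise the Hahn--Banach theorem would give a bounded linear form $\ell\ne0$ vanishing on it, and the series $\sum_i\ell(\partial^ie_l)(t_j-\xi_j)^i/i!$ would form a solution. Passing to adjoints, we find a matrix $Q$ of differential operators with $\|\cL_0Q-1\|<1$, where $\cL_0$ is the operator of $\Hom(V',V'')$.

Choose a basis of $V$ near $x$ which is very close to a basis adapted to $V'\oplus V''$. The blocks $N_{12},N_{21}$ of the matrix of $\nabla(\partial)$ are then very small at $x$. The graph of a matrix $Y$ is stable under $\nabla(\partial)$ if and only if
$$\cL Y:=\partial Y+N_{22}Y-YN_{11}=YN_{12}Y-N_{21}.$$
Take $\rho'<\rho$ close to $\rho$ and an affinoid neighborhood $U$ of $x$. The functions on $U$ with $|\partial^if/i!|_U\,\rho'^i\to0$ form a Banach algebra, for the supremum of these numbers. On it $\partial^i$ has norm $\le|i!|\rho'^{-i}$. Any given germ belongs to it for $U$ small, and its norm tends to $|f(x)|$ as $U$ shrinks. We approximate the coefficients of $Q$ by germs. Then $\cL$ has a right inverse on this algebra, with a bound independent of the approximations. The equation for $Y$ is now solved by the contraction principle.

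The graph of $Y$ has fiber $V'$ over $H$, since $\Hom(V',V'')$ has no horizontal section. For the same reason it is stable under the other derivations at $x$. It is then stable near $x$, since a germ which vanishes at $x$ is zero.
\end{proof}

\section{Curves over a valued field of higher rank}
\subsection{Statement}\label{setting}

Let $M$ be defined near an Abhyankar point $x$ of $\cX$, and let $\LL$ be an algebraic closure of $k(\cX)$. Consider a valuation $v$ of $\LL$, extending that of $k$, which induces $x$ on $k(\cX)$ when infinitesimal values are ignored. We say that $v$ lies \emph{above} $x$. Such a $v$ has finite rank. Suppose that it is not real valued. We choose a transcendence basis $s_1,\dots,s_{n-1},t$ of $\LL$, and let $F$ be the algebraic closure of $k(s_1,\dots,s_{n-1})$ in $\LL$. The choice is made as follows.

If $v$ is not an Abhyankar valuation, we put bases of its value group and of its residue field among the $s_i$. This gives case (I).

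\begin{enumerate}
\item[(I)] $F(t)/F$ is immediate. The set of the $\log|t-a|$, $a\in F$, has no minimum. Let $\delta>0$ generate the smallest convex subgroup of $\log|F^\times|$ modulo which it has one. Then $\delta$ is infinitesimal, because $x$ is Abhyankar.
\end{enumerate}

If $v$ is Abhyankar, we take a basis adapted to values and residues, with $\log|t|>0$ in the smallest non-zero convex subgroup $\Delta$. There are three possibilities.

\begin{enumerate}
\item[(T)] $\Delta$ contains some $\delta>0$ of $\log|F^\times|$. Then $|t|$ is approached from two sides by values of $F$, to within arbitrarily small rational multiples of $\delta$.
\item[(O)] $\Delta\cap\log|F^\times|=0$, and $F$ is not real valued. Let $\delta>0$ generate the smallest non-zero convex subgroup of $\log|F^\times|$. Then $v$ lies on one side of a vertex $y_r$, given by $|t|=r$, and is closer to it than any other $F$-vertex.
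\item[(R)] $F$ is real valued, and $v$ lies in the same way next to the vertex $x$.
\end{enumerate}

By (f), the same description, with the same $\delta$, holds on every finite covering of the $t$-line over $F$. We take for $t$ the coordinate of an $F$-disk or $F$-annulus containing $v$. In this section we exclude case (R).

Let $K$ be an ultraproduct of algebraically closed complete extensions $K_i$ of $k$, with value group $\R_{>0}$, for a countably incomplete ultrafilter. Suppose given an embedding of valued fields $F\subset K$ over $k$. An \emph{internal} object is a family of objects over the $K_i$, and the results of sections 1 and 2 hold for internal objects. Curves over $K$ are internal. Restriction of $M$ to the fibers defined by $F\subset K$ gives an internal connection near $v$, again denoted by $M$. Ranks and degrees are ordinary integers unless we say otherwise, and monodromy groups are ordinary algebraic groups over $K$. We write $O(\delta)$ for a bounded multiple of $\delta$, $o(\delta)$ for an infinitesimal multiple, and $\st$ for the standard part.

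\begin{prop}\label{fiber}
Assume:
\begin{enumerate}
\item[(H)] for every $F$-vertex $y$ at infinitesimal distance from $v$, on any finite covering, there is a further finite Galois covering over $F$ on which $M$ is solvable above $y$.
\end{enumerate}
Then on some finite covering over $F$, $M$ is Robba on an $F$-disk or $F$-annulus containing $v$.
\end{prop}

Note that (H) passes to coverings and to objects of $\la M\ra$.

\subsection{A first bound for the breaks}

\begin{lemma}\label{lip}
Let $y_1$ be an $F$-vertex, infinitesimally close to $v$, at which $M$ is solvable. At a point $y$ of an $F$-disk or $F$-annulus, at infinitesimal distance $d$ from $y_1$, we have $I(y)=O(d)$.
\end{lemma}
\begin{proof}
Let $t$ be the coordinate of the disk or annulus. After replacing $\cX$ by a covering, we may assume that $\partial=d/dt$ is a regular vector field on $\cX$. Choose affine coordinates $z_l$, with $|z_l(x)|<1$, such that $M$ is free on $\{|z_l|\le1\}$. Let $g_n$ run over the $\partial^nz_l/n!$ and the entries of the matrix of $\nabla(\partial)^n/n!$. These functions are bounded by $c^n$ on that affinoid. So near $x$, up to an error $e^{-c'n}$ with $c'$ as large as we like, $g_n$ is a polynomial of degree $O(n)$. The logarithm of its absolute value then has slopes $O(n)$ along the curve.

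Let $\rho(y)$ be the radius of the image of $y$ in the $t$-line. Its logarithm is bounded and has bounded slopes. It follows that
$$\psi(y)=\max\big(-\log\rho(y),\ \limsup\tfrac1n\log|g_n(y)|\big)$$
satisfies $\psi(y)-\psi(y_1)=O(d)$. Now $e^{-\psi(y)}$ is the largest radius of a $t$-disk which lifts to $D_y$ and on which $M$ is trivial. Let $\psi_0$ be the same function for the trivial connection. At $y_1$ we have $\psi=\psi_0$, and at $y$ we have $\psi-\psi_0=I$.
\end{proof}

Choose an $F$-vertex at distance $O(\delta)$ from $v$, namely $y_r$ in case (O), and apply (H) to it. After this covering we may and shall assume that
$$I=O(\delta)\ \text{ near }v,\qquad\text{and }\ I=O(\log(|t|/r))\ \text{ in case (O)}.$$

\subsection{Annuli}\label{annuli}

In case (T), a \emph{small annulus} is an $F$-annulus containing $v$, of width $O(\delta)$. In case (O), it is an internal annulus $r'<|t|<\beta$, where $r'\ge r$, $\log(r'/r)=o(\delta)$, and $\st(\log(\beta/r)/\delta)$ is positive and finite. We put $K_0=F$ in these two cases.

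We shall also need a third case (O$'$). Its small annuli are defined as in (O), but their center, $r$, and the coverings are only defined over $K_0=K$. We assume there that $I=O(\log(|t|/r))+o(\delta)$, and that the skeleton of each small annulus contains points, at distance not $o(\delta)$ from $r$, at which $M$ becomes solvable on a covering of finite degree. In all three cases (f) shows that a covering over $K_0$ is a union of annuli of the same kind above a small annulus.

\begin{lemma}\label{affine}
Every object of $\la M\ra$ has affine breaks on some small annulus.
\end{lemma}
\begin{proof}
Let $\phi$ be a partial sum of the breaks. It is convex, non-negative and $O(\delta)$, with discrete slopes. In the one-sided cases $\phi=o(\delta)$ at the inner end. So its slopes further out are non-negative and bounded, and they take a least value. The internal set where this value is taken contains a small annulus.

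In case (T), $\phi$ has finitely many pieces near $v$. At an $F$-vertex $y$, (H) embeds the object, on $D_y$, in a sum of copies of the direct image of $\cO$ by a covering over $F$. By (\ref{herbrand}), $\phi(y)\in\log|F^\times|$. So the pieces met by the $F$-vertices just below and just above $v$ have their coefficients in $\Q$ and $\log|F^\times|$. If they were distinct, they would meet at a value of $F$ lying between all the values below $v$ and all those above. There is no such value.
\end{proof}

Call a torsor \emph{subordinate} if, on every generic disk, it belongs to the category generated by $M$.

\begin{lemma}\label{algebraic}
A subordinate $\mu_p$-torsor $L$ on a small annulus is isomorphic, on a smaller one, to $\AS(f)$ with $f\in K_0[t,1/t]$. In case (I), the same holds on $F$-disks containing $v$, with $f\in F[t]$.
\end{lemma}
\begin{proof}
By lemma \ref{normal}, $L\cong\AS(f)$ for an internal Laurent series $f$ with $\log|f|\le O(\delta)$. If we move a boundary inwards by a positive standard multiple of $\delta$, the corresponding tail of $f$, beyond some finite degree, becomes $<1$ and can be dropped.

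In the one-sided cases we cannot move the inner boundary that far. Write $f=f_++f_-$, with $f_-$ the polar part. By (a), $I(\AS(f_+))$ has slopes $\ge1$ and $I(\AS(f_-))$ has slopes $\le-1$ where they are positive. So $I(L)$ is their maximum. It is $o(\delta)$ at the inner end. Hence $\AS(f_-)$ is Robba on a small annulus, and trivial there by lemma \ref{tame}.

Thus in all cases we may take $f\in K[t,1/t]$, and $f\in K[t]$ except in case (T). This settles (O$'$).

In case (T), choose $F$-vertices on both sides of $v$. In cases (O) and (I), choose one on the outer side. By (H), $\AS(f)$ is unramified above these vertices on certain coverings over $F$. Consider all $f'$ of the same degree and size with this property. Call two of them equivalent if $\AS$ of their difference is unramified at the chosen vertices. By (g) this relation is defined over $F$. It has finitely many classes, since a class is determined by characters of finite inertia groups. So $f$ is equivalent to some $f'$ with coefficients in $F$. By convexity or transfer, $\AS(f-f')$ is Robba on the annulus or disk bounded by the chosen vertices. It is therefore trivial there.
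\end{proof}

\begin{prop}\label{tower}
There is a finite tower of subordinate coverings of prime degree, defined over $K_0$, on which $M$ is Robba above a small annulus.
\end{prop}
\begin{proof}
Let $G$ be the stable monodromy group. Suppose first that $G$ is not connected, and let $Z$ be the covering with group $Q=\pi_0(G)$. By lemma \ref{affine} and (c), the part of break $0$ of the direct image of $\cO_Z$ is a subconnection. Its fiber consists of the invariants of the wild inertia group $P$ in the regular representation. So $P$ is normal in $Q$, and $Z/P$ splits over all generic disks. By lemma \ref{tame}, $Q/P$ is cyclic of order prime to $p$. Thus $Q$ has a character of prime order. It is defined over $K_0$, by lemma \ref{tame} or lemma \ref{algebraic}. On the corresponding covering $G$ becomes smaller. After finitely many steps $G$ is connected.

Lemmas \ref{affine} and \ref{central} now show that $M$ is a direct sum of connections $V$ with $\End\,V$ Robba. On a generic disk where $M$ has finite monodromy, such a $V$ is a sum of copies of a character of $p$-power order. So some $V^{\otimes p^j}$ is solvable at a point on each side of $v$ in case (T), and at an outer point in the other cases. By convexity and (b) it is Robba on a small annulus.

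If $j>0$, apply proposition \ref{twistann} to $W=V^{\otimes p^{j-1}}$. The resulting torsor is subordinate, hence defined over $K_0$. On the corresponding covering $j$ has decreased. We conclude by induction.
\end{proof}

This proves proposition \ref{fiber} in case (T). It also proves it in case (O), since a convex function which tends to $0$ at $r$ and vanishes on $(r',\beta)$ vanishes on $(r,\beta)$.

\subsection{Constancy of the radius at an immediate valuation}

We are now in case (I). Choose $a_n\in F$ such that the $\rho_n=|t-a_n|$ decrease and are cofinal among the $|t-a|$. The numbers $\st(\log(\rho_n/\rho_0)/\delta)$ may be assumed strictly decreasing. If they tend to $-\infty$, then $M$ is trivial on a small disk by transfer, since $I=O(\delta)$. So suppose that they have a finite limit, and choose $r$ with $\st(\log(r/\rho_0)/\delta)$ equal to it.

By saturation there is $a\in K$ with $|a-a_n|\le\rho_n$ for all $n$. Let $y_\rho$ be the boundary of the disk of center $a$ and radius $\rho$. The points $y_{\rho_n}$ are $F$-vertices. The partial sums of the breaks of an object of $\la M\ra$ are convex and $O(\delta)$ for $re^{-\delta}\le\rho\le\rho_0$. So the breaks are affine on a \emph{terminal segment} $r'<\rho<\rho_n$, with $\log(r'/r)=o(\delta)$.

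\begin{prop}\label{constant}
For every object of $\la M\ra$, either $I=0$ or $R$ is constant on a terminal segment.
\end{prop}

It suffices to treat $M$ itself. Put $\iota=\lim_n\st(I(y_{\rho_n})/\delta)$.

\begin{proof}[Proof when $\iota=0$]
We have $I=\sigma\log(\rho/r)+o(\delta)$ with $\sigma\in\Q$. By (a), either $I=0$ or $\sigma\ge1$, and $\sigma=1$ means that $R$ is constant. We suppose $\sigma>1$ and derive a contradiction.

\emph{Step 1.} We are in case (O$'$) for the annuli centered at $a$. Take the Galois closure of the tower of proposition \ref{tower}. It is a covering $Z$ of a small annulus by an annulus, defined over $K$, with some coordinate $u$. Let $Q$ be its group and $P$ the wild subgroup. Since the tower is subordinate, $Z$ splits over a subdisk of a generic disk if and only if $M$ is trivial there. Also, by (H), $Z$ becomes unramified at $y_{\rho_n}$ on a Galois covering $Y_n$ defined over $F$.

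Let $K_1\subset K$ be algebraically closed and of finite transcendence degree over $F$. We take it large enough to contain $a$, an element $b_0$ of absolute value $r$, and a field of definition of $Z$. From now on we coarsen the valuations of $F$ and $K_1$ by ignoring $o(\delta)$. Inertia groups only shrink under coarsening, so the property of $Y_n$ persists. If now $r\in|F^\times|$, we take $b_0\in F$. The $\rho_n$ now converge to $r$, and $F(a)/F$ is immediate.

Put $\tau=(t-a)/b_0$ and normalize $u$ by $|u|^{|Q|}=|\tau|$. For $1\ne g\in P$, (\ref{herbrand}) gives $e^{-I}\le|gu/u-1|<1$. Hence $|gu/u-1|=|u|^{-i(g)}$ near $r$, with $i(g)>0$. So $Z$ reduces at its inner end to a Galois extension $\mathfrak l$ of $\mathfrak k=\widetilde K_1((1/\tau))$, with group $Q$ and lower ramification numbers $i(g)$. Let $m$ be the largest of these, and put $i(1)=\infty$. By (\ref{herbrand}), $\sigma=|Q|^{-1}\sum_{g\in P}\min(m,i(g))$. This is the largest upper ramification break of $\mathfrak l/\mathfrak k$ \cite[IV.3]{Se}.

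\emph{Step 2.} Adjoin to $F$ lifts of bases of the values and residues of $K_1$ over $F$, including $b_0$, and let $F_1$ be the algebraic closure. Then $K_1/F_1$ is immediate. No element $c$ of $F_1$ satisfies $|c-a|\le r$. Indeed such a $c$ would be transcendental and immediate over $F$, contrary to Abhyankar's inequality.

So for $b\in F_1$ with $|b|\le1$, the elements $a$ and $a+bb_0$ generate isomorphic valued extensions of $F_1$. Let $K'$ be a maximal immediate extension of $K_1$. By Kaplansky's uniqueness theorem \cite{Ka}, there is an automorphism $\gamma$ of the valued field $K'$ over $F_1$ with $\gamma(a)=a+bb_0$. It acts trivially on values and residues, and sends $\tau$ to $\tau-b$. So the conjugate covering $Z^\gamma$ reduces to the translate of $\mathfrak l$ by $\tilde b$.

The absolute inertia group at $y_{\rho_n}$ acts on $Z$ through the inertia group of $Y_n$. As $\gamma$ acts trivially on the latter, $Z$ and $Z^\gamma$ define the same quotient of it. On the other hand, the wild subgroup of the composite of $Z$ and $Z^\gamma$ at the inner end is contained in its inertia group at $y_{\rho_n}$, for $n$ large. It follows that the composite of $\mathfrak l$ with any of its translates is tame over $\mathfrak l$.

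\emph{Step 3.} Let $\Lambda\subset\widetilde K_1$ be a group of translations, of order $p^j$. Let $\mathfrak m$ be the Galois closure of $\mathfrak l$ over $\mathfrak k^\Lambda$. By step 2 it is tame over $\mathfrak l$, so its wild inertia group over $\mathfrak k^\Lambda$ has order $p^j|P|$. The extension $\mathfrak k/\mathfrak k^\Lambda$ has the single break $1$. So the largest upper break of $\mathfrak m/\mathfrak k^\Lambda$ is $1+(\sigma-1)/p^j$.

Take an irreducible representation with this break. The $p$-part of its dimension is the dimension of an irreducible representation of the wild inertia group, so it is at most $(p^j|P|)^{1/2}$. Its Swan conductor is an integer. Hence the $p$-adic valuation of $\sigma-1$ is at least $\frac12(j-\log_p|P|)$. As $j$ is arbitrary, $\sigma=1$.
\end{proof}

\begin{proof}[Proof when $\iota>0$]
We shall find polynomials over $F$ which compute $R$ on a terminal segment.

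\emph{Step 1: choice of scale.} Let $q$ be a (nonstandard) power of $p$ such that $\kappa=\st(q\iota\delta/\log\omega^{-1})$ lies in $[1,p)$. We may assume that $\kappa>1$. To see this, normalize $t$ so that $|t|\le1$ is a very small $F$-disk around $v$, and pull back by $t=z^p-cz$. Here $c\in F$ and $|c|=e^{-(p-1)b\delta}$, for a small positive rational $b$. This map multiplies $R$ by $|c|^{-1}$. So it does not affect the constancy of $R$, and it lowers $\iota$ by approximately $(p-1)b$.

Put $\lambda=\omega^{(\kappa-1)/2}$. Choose a standard $\eta>0$, small in terms of $p,\mu,\kappa$, and then a standard $\ve>0$, small in terms of $\eta$. Normalize $t$ so that $|t|\le1$ is an $F$-disk containing $v$, inside a disk $|t|\le\rho'$ with $\st(q\log\rho')>0$. We take these disks so small that $\rho^q$ and $R^q/\omega^\kappa$ lie in $[e^{-\ve},e^{\ve}]$ for $r<\rho\le\rho'$.

Then $M$ has an antecedent $M'$ on $|T|\le\rho'^q$, where $T=t^q$. At the image of $y_\rho$, the spectral radius of $\nabla(d/dT)$ on $M'$ is $\omega/R^q$. Put $\Theta=\omega^{1-\kappa}e^{2\ve}$. At the boundary of the disk there is a norm for which this operator has norm less than $\Theta$. By the lattice lemma \cite[8.6.1]{Ke22}, $M'$ has a basis in which the matrix $N$ of the operator satisfies $|N|\le\Theta$. Write
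$$\det(X+N/\pi)=\sum_jQ_j(T)X^{\mu-j},\qquad|Q_j|\le\Gamma^j,\qquad\Gamma=\Theta/\omega .$$

\emph{Step 2: the $Q_j$ compute $R$.} At the image of $y_\rho$, let $\theta_0$ be the largest absolute value of an eigenvalue of $N$. For $\theta_0\le\theta\le\Theta$, consider the norm $\max_{i<\mu}\theta^{-i}|N^iw|$. For it, $N$ has norm $\le\theta$ by Cayley--Hamilton, and $d/dT$ has norm $\le e^\ve(\Theta/\theta)^{\mu-1}$. The latter is $<\theta$ as soon as $\theta\ge\Theta e^{-4\ve}$. The spectral radius of $d/dT+N$ is at least $\Theta e^{-3\ve}$. So first $\theta_0>\Theta e^{-4\ve}$, and then the spectral radius equals $\theta_0$. Thus
\begin{equation}\label{RQ}
R^{-q}=\max_j|Q_j(t^q)|^{1/j}\ \ge\ \Gamma e^{-3\ve}\qquad\text{at }y_\rho,\quad r<\rho\le1.
\end{equation}

\emph{Step 3: eigenvalues give characters.} Let $\Xi_0$ be a generic point, over $K$, of $|T|\le1$. Let $\Xi=\xi^q$ be a generic point of the disk $|T-\Xi_0|\le\lambda$. Let $\theta$ be an eigenvalue of $N(\Xi_0)$, with eigenvector $w$. On that disk the operator $D=d/dT+N-\theta$ has norm $\le\Theta$, and $|Dw|\le\Theta\lambda|w|$.

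Let $D^m+\dots+c_0$ be the minimal operator killing $w$. By the theorem of Christol and Dwork \cite[\S\S6.5--6.6]{Ke22}, the slopes of its Newton polygon which exceed $|d/dT|=1/\lambda$ give the spectral radii of the constituents. So $|c_i|\le\Theta^{m-i}$, and hence $|c_0|\le\Theta^m\lambda$. By the same theorem, and since $1/\lambda\le\Theta\lambda$, some constituent has spectral radius at most $\Theta\lambda^{1/\mu}$. So $D$ has a non-zero solution at $\Xi$ of radius at least $\omega/(\Theta\lambda^{1/\mu})>\omega^\kappa e^\eta$.

Choose $\lambda_1\in|F^\times|$ with $\omega^\kappa e^{\eta/2}\le\lambda_1^q\le\omega^\kappa e^\eta$. On $|T-\Xi|<\lambda_1^q$, $M'$ contains the connection whose solution is $\exp(-\theta(T-\Xi))$. Raising this solution to the $p$-th power, we see that the connection is $\AS(\theta(T-\Xi)/\pi)$, up to inversion. Let $c^q=\theta/\pi$. On $|t-\xi|<\lambda_1$ the binomial expansion gives
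$$|t^q-\xi^q-(t-\xi)^q|\le\lambda_1^q\,\omega^{(p-1)(1-\kappa/p)} .$$
As $\kappa<p$ and $\eta$ is small, the inverse image of our torsor is $\AS(c^q(t-\xi)^q)\cong\AS(c(t-\xi))$. So this torsor is contained in $M$ on $|t-\xi|<\lambda_1$.

\emph{Step 4: rationality.} The point $\xi$ is generic above the $F$-vertex $y_1$. By (H), $\AS(c(t-\xi))$ is trivial on a certain finite covering of $|t-\xi|<\lambda_1$, defined over the algebraic closure $F_\xi$ of $F(\xi)$. By (g) and \S\ref{frob}, the elements $c$ with this property and with $\log(|c|\lambda_1)$ below a fixed multiple of $\delta$ form a finite union of balls of radius $1/\lambda_1$, which is definable over $F_\xi$. So each of the $\mu$ numbers $c$ of step 3 is within $1/\lambda_1\le(\Gamma e^{-\eta/2})^{1/q}$ of $F_\xi$.

Truncate $Q_j$ to a polynomial of finite degree, with error $\le\Gamma^je^{-\eta}$ on $|T|\le1$. This is possible because $\st(q\log\rho')>0$. Taking $q$-th roots of its coefficients, we get $H_j\in K[t]$ with
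$$|H_j(t)^q-Q_j(t^q)|\le\Gamma^je^{-\eta}\qquad(|t|\le1).$$
Raising to the $q$-th power is additive modulo $p$, and $|Q_j(\Xi)-Q_j(\Xi_0)|\le\Gamma^j\lambda$. So $H_j(\xi)$ is within $\ve_j:=(\Gamma^je^{-\eta/2})^{1/q}$ of the $j$-th elementary symmetric function of the numbers $c$. It is therefore within $\ve_j$ of an element of $F_\xi$.

This last assertion is a first order property of $\xi$ over $K$. It thus holds at all points of $|t|\le1$ outside finitely many residue classes. At such points of $F$, it says that $H_j$ takes a value within $\ve_j$ of $F$. By Lagrange interpolation there is $H_j'\in F[t]$ with $|H_j-H'_j|\le\ve_j$ on $|t|\le1$.

Since $3\mu\ve<\eta/2$, (\ref{RQ}) now gives $R^{-1}=\max_j|H'_j|^{1/j}$ at $y_\rho$. A polynomial over $F$ has constant absolute value on a small $F$-disk containing $v$. So $R$ is constant on a terminal segment.
\end{proof}

\begin{proof}[End of the proof of proposition \ref{fiber}]
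By proposition \ref{constant}, lemma \ref{disks} applies to the stable monodromy group $G$ on the $F$-disks containing $v$. If $G$ is not connected, it has a character of order $p$. This character is defined over $F$ by lemma \ref{algebraic}. On the corresponding covering we are again in case (I), with a smaller group. So we may assume that $G$ is connected, hence a torus. By (H) and transfer, each of its characters has finite order on a smaller disk. So $G=1$, and $M$ is trivial on an $F$-disk containing $v$.
\end{proof}

\section{The structure of integrable connections}
\subsection{Solvable connections}

\begin{prop}\label{valuation}
Let $M$ be solvable at the Abhyankar point $x$, and let $v$ be a valuation of $\LL$ above $x$. Then $M$ is Robba on a semialgebraic set containing $v$, in a model of some finite extension of $k(\cX)$.
\end{prop}
\begin{proof}
We use descending induction on the transcendence degree over $\kt$ of the residue field of $v$. This is maximal exactly when $v$ is real valued, and then lemma \ref{patch} applies. Otherwise choose $F$ and $t$ as in \S\ref{setting}.

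\emph{Nearby vertices.} In cases (I), (T) and (O), an $F$-vertex infinitesimally close to $v$ lies above $x$, and has larger residual transcendence degree than $v$. So the proposition holds for it.

In case (R), apply theorem \ref{lmt} over the completion of $F$, in the direction of $v$. By Krasner's lemma the resulting covering comes from a covering over $F$. On it $M$ is Robba on an $F$-annulus $A$ which contains $v$ and ends at a point $x'$ above $x$. By corollary \ref{skeleton}, $M$ is solvable at all points of the skeleton of $A$. So by lemma \ref{patch} the proposition holds for $x'$ and for the $F$-vertices of that skeleton.

\emph{The fibers.} Consider all families $U\to U_{\cS}$ of disks or annuli containing $v$, on models of finite extensions of $k(\cX)$, and contained in the domain of $M$. They form a directed set, by (f). We claim that $M$ is Robba on all the fibers of one of them.

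If not, choose for each family a point of its base, with values in some field $K_i$, whose fiber is not Robba. Take an ultraproduct along the directed set, multiplied by $\mathbb N$. The chosen points define an embedding of valued fields $F\subset K$. The internal connection $M$ is then Robba on no $F$-disk or $F$-annulus containing $v$, on any covering.

On the other hand, if a semialgebraic set contains an $F$-vertex $y$, it contains the internal generic disk $D_y$, all of whose points induce the valuation $y$. So in cases (I), (T) and (O), the previous paragraph gives (H), and proposition \ref{fiber} gives a contradiction. In case (R), the internal connection is solvable at $x'$ and at a vertex of $A$. By convexity it is Robba on the annulus between them, which is again a contradiction.

\emph{A section.} Let $U\to U_{\cS}$ be as in the claim. Its generic fiber contains an $F$-vertex $y$ for which the proposition holds. So on some covering, $M$ is Robba on a semialgebraic set $U'$ which contains $y$ and maps into $U$. By quantifier elimination $U'$ has an $F$-point. After extending $k(\cS)$ and shrinking $U_{\cS}$, this point is a section of $U$ along which $M$ is Robba. By corollary \ref{glue}, $M$ is Robba on $U$.
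\end{proof}

\begin{proof}[Proof of theorem \ref{solv}]
Fix a real valuation of $\LL$ extending $x$. The valuations of $\LL$ which refine it correspond to the valuations of its residue field over $\kt$. They form a compact space for the constructible topology. So finitely many of the sets given by proposition \ref{valuation} cover this space.

Take a model $\cX'$ of a common finite extension, and let $x'$ be the corresponding point. We get a semialgebraic set $U\subset\cX'$ on which $M$ is Robba, and which contains every valuation above $x'$. This set is a neighborhood of $x'$. Otherwise a net of points outside $U$ would converge to $x'$, and an ultralimit of it would be a valuation above $x'$ not in $U$.
\end{proof}

\begin{prop}\label{untwist}
Let $W$ be defined near an Abhyankar point $x$, with $\End\,W$ and $W^{\otimes p}$ Robba. Then $W$ is Robba on an \'etale neighborhood of $x$.
\end{prop}
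\begin{proof}
We use induction on the dimension, the case of dimension $0$ being trivial. Choose a fibration in curves $\cX\to\cS$ near the generic point, and let $s$ be the image of $x$. Then $s$ is Abhyankar, and $x$ gives a point of type (2) or (3) of the geometric fiber. By propositions \ref{twistann} and \ref{twist2}, $W$ becomes Robba near that point on a covering of the fiber. This covering is induced by an \'etale neighborhood of $x$.

Choose an $F$-annulus there, with $x$ in the closure of its skeleton, and an $F$-section of it. By induction, the restriction of $W$ to the section is solvable at $s$, after a covering of $\cS$. By corollary \ref{skeleton}, $W$ is then solvable at $x$. We conclude by theorem \ref{solv}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of theorem \ref{main}]
We use induction on $n=\dim X$. Let $x\in X$.

\emph{Suppose that $x$ is Abhyankar.} Choose a connected \'etale neighborhood on which the monodromy group $G$ of $E$ is stable. It is connected, since $\pi_0(G)$ defines a finite \'etale covering. By stability, a subconnection defined near $x$ is a subobject in $\la E\ra$. So by lemma \ref{riccati}, lemma \ref{central} applies to each of the disks $D_j$. Hence $E=\bigoplus E_\chi$ with $\End\,E_\chi$ solvable at $x$. By theorem \ref{solv} we may assume that the $\End\,E_\chi$ are Robba.

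Let $E_\chi$ have rank $\mu$. Near $x$ its determinant is $(\cO,d+\alpha)$ for a closed form $\alpha$. Put $L=(\cO,d+\alpha/\mu)$ and $V=E_\chi\otimes L^{-1}$. On any open disk the monodromy of $V$ is scalar and has determinant $1$, and a character of order prime to $p$ is trivial there. So $V^{\otimes p^j}$ is Robba, where $p^j$ is the $p$-part of $\mu$. We apply proposition \ref{untwist} successively to $V^{\otimes p^{j-1}},\dots,V$. Then $V$ is Robba on an \'etale neighborhood of $x$, and $E_\chi=L\otimes V$.

\emph{Suppose that $d(x)<n$.} Choose $d(x)$ functions lifting bases of the values and residues at $x$. Their differentials are independent at $x$, so they are part of a system of \'etale coordinates. Forgetting one of the other coordinates, we get a smooth fibration $X\to S$. Let $s$ be the image of $x$. Then $x$ gives a point of type (1) or (4) of the geometric fiber above $s$.

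We claim that $E$ is trivial on an \'etale neighborhood of that point in the fiber; for type (4) this is the theorem of \cite{DMY}. For type (1) it is Cauchy's theorem. For type (4), the stable monodromy group on \'etale neighborhoods is connected. By theorem \ref{type4} and lemma \ref{disks} it is a torus. A connection $d+dg$ on a disk has finite order on any smaller disk, since $\exp(p^jg)$ converges there for large $j$. So the torus is trivial, which proves the claim.

Pass to \'etale neighborhoods of $x$ and $s$. There is then a function $z$ which identifies a neighborhood of $x$ in its fiber with the disk $|z|\le1$, in such a way that $|z(x)|<1$ and $E$ is trivial on that disk. By \cite[3.4.1]{Be}, this identification extends over a neighborhood of $s$. The spectral radius of $\nabla(d/dz)$ at the boundary point of the fiber is an infimum of continuous functions on $S$, namely of the $m$-th roots of the norms of its $m$-th powers. So it is upper semicontinuous. Fix $\rho$ with $|z(x)|<\rho<1$. By transfer, $E$ is trivial on $|z|<\rho$ in all the fibers near $s$.

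Thus near $x$, $E$ is the inverse image of its restriction to $z=0$. The inductive hypothesis applies to that restriction, and the conclusion is stable under inverse image.
\end{proof}

\begin{proof}[Proof of corollary \ref{alter}]
Finitely many of the \'etale neighborhoods of theorem \ref{main} cover $\cX^{\rm an}$. They are open subsets of varieties \'etale over $\cX$. Let $\mathcal Y$ be a desingularization of the normalization of $\cX$ in a Galois extension containing their function fields. The Galois group is transitive on the fibers of the normalization. So locally on $\mathcal Y^{\rm an}$, the map to $\cX^{\rm an}$ factors through one of these neighborhoods.
\end{proof}

\begin{proof}[Proof of corollary \ref{isoc}]
Lift an affine open subset of the variety to a smooth scheme over $k^\circ$, and let $x$ be the point above the generic point of the special fiber. Then $\mathcal E$ is realized by a connection $M$ near $x$, which is solvable at $x$. Let $(X',x')$ be given by theorem \ref{solv}. We take for our extension the residue field of $\sH(x')$.

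A divisorial valuation of this field is given by a divisor on a smooth affine model. Lifting local coordinates identifies the germ $(X',x')$ with the corresponding germ in a lift of that model, and the inverse image of $M$ realizes the inverse image of $\mathcal E$. The differential module in question is its restriction to an annulus over the Gauss field of the divisor. The skeleton of this annulus tends to $x'$. Near $x'$ the connection is trivial on all generic disks, which is the Robba condition.
\end{proof}

\end{document}
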